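# Maximal $L^1$-regularity and the moving shoreline problem for the viscous Saint-Venant equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A viscous shallow lake whose shoreline moves with the fluid is studied in a smooth basin of arbitrary shape. We prove that small perturbations of the state of rest, with no symmetry, generate unique global solutions which return to rest. When there is no bottom friction, we exclude only the basins that admit a rigid rotation or a rigid oscillation. The result holds in every dimension $n\ge2$ for the vacuum free boundary problem of the compressible Navier–Stokes equations with pressure $\rho^\gamma$ and degenerate viscosity $\rho^\theta$, $0<\theta<\gamma$. The proof uses maximal $L^1$-regularity on dyadic layers along the shoreline and a div-curl structure of the Lagrangian pressure force.

## 1. Introduction and Main Results

We study a viscous fluid held in a potential well and surrounded by vacuum. It fills a domain $\Omega_t\subset\mathbb R^n$, $n\ge2$, whose boundary moves with the fluid. The density $\rho>0$ and the velocity $u$ solve
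$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0&\text{in }\Omega_t,\\
\rho(\partial_tu+u\cdot\nabla u)+\rho\nabla(\rho^{\gamma-1}+\Phi)+\kappa\rho^{\theta'}u=\operatorname{div}\big(\rho^\theta\,\mathbb S(\nabla u)\big)&\text{in }\Omega_t,\\
\rho=0,\qquad \rho^\theta\,\mathbb S(\nabla u)\nu_t=0&\text{on }\partial\Omega_t.
\end{cases}\tag{1.1}
$$
Here $\nu_t$ is the unit normal, $\Phi\in C^\infty(\mathbb R^n)$ is given, $\mathbb S(M)=\mu(M+M^\top)+\mu'(\operatorname{tr}M)I$, and
$$
\gamma>1,\quad 0<\theta<\gamma,\quad \mu>0,\quad 2\mu+n\mu'>0,\quad\kappa\ge0,\quad\theta'\ge\max\{0,\theta-\gamma+1\}.\tag{1.2}
$$
The choice $n=\gamma=2$, $\theta=1$, $\theta'=0$ gives the viscous Saint-Venant system with laminar friction, derived by Gerbeau–Perthame [GP] and Marche [Ma]. In that case $\rho$ is the depth, $\Phi$ is the elevation of the bottom, and $\partial\Omega_t$ is the shoreline.

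Let $\Omega$ be a bounded component of $\{\Phi<0\}$ with $\nabla\Phi\ne0$ on $\Gamma=\partial\Omega$. Islands are allowed. Put
$$
w=-\Phi,\quad \alpha=\tfrac1{\gamma-1},\quad\beta=\alpha+1,\quad b=\alpha\theta,\quad b'=\alpha\theta',\quad\varsigma=\beta-b>0 .
$$
The *lake at rest* is the solution $\bar\rho=w^\alpha$, $u=0$ in $\Omega$. Its density, pressure and viscosity all vanish on $\Gamma$.

For depths bounded away from zero, Sundbye [Su] obtained small global solutions in a fixed domain. Bresch–Desjardins [BD] and Vasseur–Yu [VY] constructed weak solutions with vacuum, but these do not describe the shoreline. For inviscid fluids the free boundary problem was solved locally in time by Coutand–Shkoller [CS] and Jang–Masmoudi [JM]; see also Lannes–Métivier [LM].

The study of the free boundary problem with degenerate viscosity goes back to Liu–Xin–Yang [LXY]. Ou–Zeng [OZ] obtained global solutions under gravity in one dimension, and Luo–Xin–Zeng [LXZ] proved the radial stability of gaseous stars. The recent global results of Chen–Zhang–Zhu [CZZ], Cao [Ca] and Hu–Xin–Yuan [HXY] also assume spherical symmetry. Without symmetry, Li–Wang–Xin [LWX] proved local well-posedness for the two-dimensional Saint-Venant system, and Gui–Wang–Wang [GWW] proved it for constant viscosity.

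To our knowledge, global existence near the lake at rest has remained open for non-symmetric motions, even in a circular basin. We settle this problem here.

Let $X=x+\xi(t,x)$ be the flow map from $\Omega$ onto $\Omega_t$, with labels chosen so that $\rho\circ X=\bar\rho/J$, where $J=\det\nabla X$ and $(\nabla X)_{ij}=\partial_jX_i$. With $v=\partial_t\xi$, system (1.1) becomes
$$
\bar\rho\,\partial_tv+\kappa w^{b'}J^{1-\theta'}v+F=\operatorname{div}(w^b\Sigma),\qquad(\xi,v)|_{t=0}=(\xi_0,v_0),\tag{1.3}
$$
where $\Sigma=J^{-\theta}\,\mathbb S(\nabla v(\nabla X)^{-1})\operatorname{cof}\nabla X$. Set $\sigma=wJ^{-1/\alpha}+\Phi(X)$, which for a lake is the elevation of the water surface. By Piola's identity the force has two forms:
$$
F=\bar\rho\,(\nabla X)^{-\top}\nabla\sigma=\beta^{-1}\operatorname{div}\big(w^\beta J^{-\gamma}\operatorname{cof}\nabla X\big)+\bar\rho\,(\nabla\Phi)(X).\tag{1.4}
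$$
We test (1.3) against $C^\infty(\bar\Omega)$ and integrate the divergences by parts without boundary terms. This encodes the stress condition.

*Definition* (The layered spaces). Fix $\delta_0>0$ such that $\nabla w\ne0$ on $\bar\Omega\cap\{w\le\delta_0\}$. Split $\Omega$ into
$$
A_0=\{w>\delta_0/2\},\qquad A_k=\{2^{-k-1}\delta_0<w\le2^{-k}\delta_0\}\quad(k\ge1).
$$
Let $Z$ denote any of the conormal fields $w\partial_i$ and $(\partial_iw)\partial_j-(\partial_jw)\partial_i$, and let $Z^I$ denote a product of $|I|$ of them. For functions on $(0,T)$ with values in a Banach space $\mathcal X$, put
$$
\|f\|_{\ell^1L^2(\mathcal X)}=\sum_{N\ge0}\|f\|_{L^2((N,N+1)\cap(0,T);\mathcal X)}\ \ge\ \|f\|_{L^1(0,T;\mathcal X)} .
$$
With $\langle f\rangle_k=2^{k/2}\|f\|_{\ell^1L^2(L^2(A_k))}$, define
$$
\|f\|_{\mathbb H^j}=\sum_{|I|\le j}\sum_k2^{-a_0k}\langle Z^If\rangle_k,\qquad\|f\|_{\mathbb M_a^j}=\sum_{|I|\le j}\sup_k2^{-ak}\langle Z^If\rangle_k .
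$$
Here $a_0=(b+1-s_0)/2$, where $0<s_0\le\frac12\min\{1,\varsigma\}$ is a small number fixed in Section 3. Fix an integer $l\ge2n+4b+4$, and set
$$
m=2(l-n-1),\qquad\mathbb E=\mathbb H^m\cap\mathbb M^l_0,\qquad Du=(u,\nabla u).
$$
A subscript $\infty$ means that $\ell^1L^2$ is replaced by $L^\infty(0,T)$. We also use these norms for time-independent functions, so that $C^m(\bar\Omega)\subset\mathbb E_\infty$.

Call a vector field $r$ *rigid* if $\nabla r+\nabla r^\top=0$. Viscosity does not damp rigid fields, so we assume:

**(R)** Either $\kappa>0$, or there is no rigid field $r\neq0$ and number $\omega\ge0$ with $\nabla(r\cdot\nabla\Phi)=\omega^2r$ in $\Omega$.

**Theorem 1.1** (Global well-posedness in Lagrangian coordinates). *Assume (1.2) and (R). There are $\varepsilon_*,C>0$ such that, if*
$$
\varepsilon_0:=\|D\xi_0\|_{\mathbb E_\infty}+\|Dv_0\|_{\mathbb E_\infty}\le\varepsilon_*,
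$$
*then (1.3) has a solution on $(0,\infty)$ with*
$$
\|Dv\|_{\mathbb E}+\|D\xi\|_{\mathbb E_\infty}\le C\varepsilon_0 .
$$
*It is unique among solutions with $Dv\in\mathbb E$ on bounded time intervals. As $t\to\infty$, $X(t)$ converges uniformly, with its conormal derivatives of order at most $l-n$, to a bi-Lipschitz map of $\bar\Omega$ onto itself. Moreover,*
$$
\|\sigma(t)\|_{L^\infty}+\int_\Omega\bar\rho|v(t)|^2\to0 .
$$

**Corollary 1.2** (Stability of the lake at rest). *Assume (1.2) and (R). Let $\sigma_0$ and $u_0$ be small in $C_b^{m+2}(\mathbb R^n)$, and let $\Omega_0$ be the component of $\{\Phi<\sigma_0\}$ near $\Omega$. Suppose that $\rho_0=(\sigma_0-\Phi)^\alpha$ on $\Omega_0$ has the same mass as $\bar\rho$. Then (1.1) has a global solution with these data, and $\rho^{\gamma-1}\simeq\operatorname{dist}(\cdot,\partial\Omega_t)$ uniformly in time. Furthermore $\partial\Omega_t\to\Gamma$ in $C^{l-n}$, and*
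$$
\int_0^\infty\|u\|_{L^\infty(\Omega_t)}dt<\infty,\qquad\|\rho^{\gamma-1}+\Phi\|_{L^\infty(\Omega_t)}+\int_{\Omega_t}\rho|u|^2\to0 .
$$

**Remark.** For real analytic $\Phi$, condition (R) is also necessary. Suppose it fails, so that $\kappa=0$.

- If $\omega>0$, then $r$ is a gradient and hence constant. The map $X=x+\varepsilon\cos(\omega t)r$ solves (1.3). This is the planar oscillation of Thacker [Th].
- If $\omega=0$, then $r\cdot\nabla\Phi$ is constant, and it vanishes at a minimum of $\Phi$. Hence $u=\varepsilon r$, $\rho^{\gamma-1}=\varepsilon^2|r|^2/2-\Phi+c_\varepsilon$ is a steady rotating solution, where $c_\varepsilon$ fixes the mass.

No compatibility condition is imposed on the data. We do not optimize $m$, claim a rate of convergence, or treat $\theta\ge\gamma$.

The strategy comes from Ogawa–Shimizu [OS], who treat incompressible flow near a half-space. They keep the Lagrangian map close to the identity for all time by maximal $L^1$-regularity, which they prove through the almost orthogonality of dyadic pieces. They then control the nonlinear terms by a div-curl structure. Related endpoint theories are due to Da Prato–Grisvard [DG], Danchin–Hieber–Mucha–Tolksdorf [DHMT] and, for compressible flow away from vacuum, Danchin–Tolksdorf [DT].

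The new obstacle is that the density relaxes at the rate pressure/viscosity, which is $w^\varsigma$ and vanishes at the shoreline. In the model equation $\partial_tp+w^\varsigma p=0$, $p(0)=1$, one has $\sup_w|\partial_tp|\simeq1/t$ for large $t$, which is not integrable. On each layer $A_k$, however, the time integral is bounded uniformly in $k$. We therefore let the distance to the shoreline play the role that frequency plays in [OS]. The main step shows that the layers are almost orthogonal to the spectral pieces of the relaxation operator.

Section 2 states the linear estimates. Section 3 proves the almost orthogonality, and Section 4 deduces the linear estimates from it. Section 5 treats the nonlinear terms, and Section 6 proves Theorem 1.1. Corollary 1.2 is derived in the Appendix.

Throughout, implicit constants are independent of $T$ and of the dyadic indices. We write $\|f\|_s=\|w^{b/2-s}f\|_{L^2(\Omega)}$, and $(\cdot,\cdot)_0$ is the inner product of $L^2(w^b)$.

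## 2. Maximal $L^1$-regularity for the linearized system

### 2.1. The linearized system

Let $V=\{u:\|Du\|_0<\infty\}$. The space $C^\infty(\bar\Omega)$ is dense in $V$. For pairs $\Theta=(\Theta_0,\Theta_1)$ and $g=(g_0,g_1)$, each consisting of a vector and a matrix, define the functionals
$$
\langle[\Theta],\varphi\rangle=\int w^b\,\Theta\cdot D\varphi,\qquad\langle\{g\},\varphi\rangle=\int\bar\rho\,(g_0\cdot\varphi+w\,g_1:\nabla\varphi).
$$
Put $\phi_u=\alpha^{-1}w\operatorname{div}u+u\cdot\nabla w$, so that $\operatorname{div}(\bar\rho u)=\alpha w^{\alpha-1}\phi_u$. We use the forms
$$
\mathfrak m(u,\varphi)=\int\bar\rho\,u\cdot\varphi,\qquad\mathfrak w(u,\varphi)=\alpha\int w^{\alpha-1}\phi_u\phi_\varphi,
$$
$$
\mathfrak a(u,\varphi)=\int\big(w^b\,\mathbb S(\nabla u):\nabla\varphi+\kappa w^{b'}u\cdot\varphi\big).
$$
Let $\mathcal L,\mathcal W:V\to V^*$ be the operators of $\mathfrak a$ and $\mathfrak w$. Hardy's inequality $\int w^p|u|^2\lesssim\int w^{p+2}|Du|^2$, valid for $p>-1$, gives
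$$
\mathfrak w(u,u)\lesssim\int w^\beta|Du|^2,\qquad\int(\bar\rho+w^{b'})|u|^2\lesssim\|Du\|_{-1/2}^2 .\tag{2.1}
$$
The kernel of $\mathcal W$ is the space of infinitesimal relabellings,
$$
\mathcal N=\{\varphi\in V:\operatorname{div}(\bar\rho\varphi)=0\}.
$$

The second form in (1.4) reads $F=\{g(\xi)\}$, where
$$
g_0(\xi)=(\nabla\Phi)(X)-\nabla\Phi,\qquad g_1(\xi)=-\beta^{-1}\big(J^{-\gamma}\operatorname{cof}\nabla X-I\big).
$$
The linearization of $\sigma$ is $-\phi_\xi$. Linearizing both forms in (1.4) therefore gives
$$
\mathcal W\xi=\{g^{\rm lin}(\xi)\},\qquad g^{\rm lin}(\xi)=\big(\nabla^2\Phi\,\xi,\ \beta^{-1}((\gamma-1)\operatorname{div}\xi\,I+\nabla\xi^\top)\big).\tag{2.2}
$$

**Theorem 2.1** (Maximal $L^1$-regularity). *Assume (R) and let $T<\infty$. Suppose that $v=\partial_t\xi$ and $\Psi$ belong to $L^2(0,T;V)$ and satisfy*
$$
\bar\rho\,\partial_tv+\mathcal Lv+[D\Psi]=[f],\qquad[D\Psi]=\mathcal W\xi+\{g\},\qquad[D\Psi]=[h]\ \text{ on }\mathcal N .
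$$
*Then*
$$
\|(Dv,D\Psi)\|_{\mathbb H^0}\lesssim\|(D\xi,Dv,g)|_{t=0}\|_{\mathbb H^0_\infty}+\|(f,h,\partial_tg)\|_{\mathbb H^0}.
$$

The function $g$ itself need not be integrable in time. This is essential, because $\xi$ does not tend to zero in general.

### 2.2. Calculus near the shoreline

The flow of $\partial_w:=|\nabla w|^{-2}\nabla w\cdot\nabla$ identifies the collar $\mathcal C=\{0<w<\delta_0\}$ with $(0,\delta_0)\times\Gamma$. In these coordinates $dx=\mathsf j\,dw\,dy$, with $\mathsf j$ smooth and positive. We write $R$ for vector fields on $\Gamma$, extended independently of $w$. In $\mathcal C$, the fields $Z$ may be replaced by $w\partial_w$ and finitely many $R$.

Fix a smooth cut-off $\chi(w)$ which equals $1$ for $w\le\delta_0/2$ and vanishes for $w\ge3\delta_0/4$. Put
$$
\mathcal If=\int_0^wf(w',y)\,dw',\qquad\mathcal A_pf=w^{-p}\,\mathcal I(w^{p-1}f)=\int_0^1\tau^{p-1}f(\tau w,y)\,d\tau .
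$$

**Lemma 2.2.** *Let $a\ge0$. The following statements hold, also for the norms with subscript $\infty$.*

(a) $\|f\|_{L^\infty(A_k)}\lesssim2^{k/2}\sum_{|I|\le n}\|Z^If\|_{L^2(A_k)}$.

(b) $\|f\|_{\mathbb M^{l+2}_{a+1/2}}\lesssim\|f\|_{\mathbb M^l_{a+1/4}}+\|f\|_{\mathbb H^m}$.

(c) $\|f\|_{\mathbb M^j_a}\lesssim\|Df\|_{\mathbb M^j_{a+1/2}}$.

(d) *$\mathcal A_p$ is bounded on $\mathbb M^j_a$ if $p>a$, and on $\mathbb H^j$ if $p>a_0$.*

(e) *If $p\ge\max\{0,b-1\}$, then $w^pf=[\Theta]$, where the map $f\mapsto\Theta$ is linear and bounded on $\mathbb H^j$ and on $\mathbb E$. This applies to $\bar\rho f$, to $w^{b'}f$, and hence to $\{g\}$.*

**Proof.** Stretch $w$ by $2^k$ on $A_k$. The conormal norms become Sobolev norms on a fixed domain, which gives (a). For (b), interpolate between the orders $l$ and $m$ with parameter $2^{-k/8}$, and use $m-l-2\ge4b$.

Integration along $\partial_w$ from the interior gives $\langle f\rangle_k\lesssim\sum_{i\le k}2^{-i}\langle Df\rangle_i$, which implies (c). The dilation $f\mapsto f(\tau w,y)$ commutes with $w\partial_w$ and $R$. Its norm is $O(\tau^{-a})$ on $\mathbb M_a^j$ and $O(\tau^{-a_0})$ on $\mathbb H^j$, which proves (d).

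For (e), the part $(1-\chi)w^pf$ is already of the required form, and
$$
\int\chi w^pf\cdot\varphi\,dx=-\iint w^{p+1}\mathcal A_{p+1}f\cdot\partial_w(\chi\,\mathsf j\,\varphi)\,dw\,dy .
$$
Here $p+1\ge b$ and $p+1\ge(b+1)/2>a_0$, so (d) applies. ∎

Let $\mathsf Z$ denote any first order conormal operator with smooth coefficients. We extend $\mathcal I$ to functionals by testing with $\mathsf j^{-1}\int_w^{\delta_0}\psi\,dw'$, where $\psi\in C_c^\infty(\mathcal C)$. This gives
$$
w^{-b}\,\mathcal I[\Theta]=-\Theta_1\nabla w+w\,\mathcal A_{b+1}\mathsf Z\Theta,\qquad w^{-b}\,\mathcal I\{g\}=w^\varsigma\big(-g_1\nabla w+\mathcal A_\beta(g_0+w\mathsf Zg_1)\big).\tag{2.3}
$$
The operator $\tilde Z=\bar\rho Z\bar\rho^{-1}$ acts on functionals by transposition. Since $Zw/w$ is smooth, there are smooth matrices $c$ such that
$$
\tilde Z(\bar\rho f)=\bar\rho Zf,\qquad\tilde Z[\Theta]=[Z\Theta+c\Theta],\qquad\tilde Z\{g\}=\{Zg+cg\}.\tag{2.4}
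$$

Let $\nu(y)$ be the unit normal to $\Gamma$, and set
$$
\mathbb N(y)=|\nabla w|^2\big(\mu I+(\mu+\mu')\nu\otimes\nu\big)\big|_\Gamma,\qquad U=w^{-b}\,\mathcal I(\bar\rho v)=w^\varsigma\mathcal A_\beta v .
$$
The matrix $\mathbb N$ is positive definite. The difference $\mathbb S(\nabla v)\nabla w-\mathbb N\partial_wv$ is a combination of $Rv$ and $w\partial_wv$ with smooth coefficients.

**Proposition 2.3** (The normal derivative). *Let $0\le a\le a_0$, $Dv\in\mathbb H^m$ and $v(0)=v_0$. If $\partial_tU-\mathbb N\partial_wv=H$ in $\mathcal C$, then*
$$
\|Dv\|_{\mathbb M_a^l}\lesssim\|H\|_{\mathbb M^l_a}+\|Dv\|_{\mathbb M^{l+1}_{a+1/2}}+\|Dv_0\|_{\mathbb E_\infty}.
$$

**Proposition 2.4** (Linear regularity). *For $T\le2$, the solution $v\in L^2(0,T;V)$ of $\bar\rho\,\partial_tv+\mathcal Lv=[\Theta]$, $v(0)=v_0$, satisfies*
$$
\|Dv\|_{\mathbb E}\lesssim\|\Theta\|_{\mathbb E}+\|Dv_0\|_{\mathbb E_\infty}.
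$$
*For any $T$, the solution of $[D\Psi]=[\Theta]$ satisfies $\|D\Psi\|_{\mathbb E_\infty}\lesssim\|\Theta\|_{\mathbb E_\infty}$.*

## 3. Almost orthogonality of the relaxation operator

The number $s_0$ is decreased finitely many times in this section. Call an operator $\mathcal O$ *almost diagonal* if it is bounded in $\|\cdot\|_s$ for $|s|\le s_0$. In that case $\|1_{A_k}\mathcal O1_{A_j}\|\lesssim2^{-s_0|k-j|}$ on $L^2(w^b)$. Since
$$
\|f\|_{\mathbb H^0}\simeq\sum_k2^{s_0k/2}\|1_{A_k}f\|_{\ell^1L^2(L^2(w^b))},
$$
such an operator is bounded on $\mathbb H^0$, and likewise on $\mathbb H^0_\infty$.

We use the weighted Korn inequality of López-García [LG]. On a bounded John domain, and for every $b\ge0$, it states that $\inf_{A^\top=-A}\|\nabla u-A\|_0\lesssim\|\nabla u+\nabla u^\top\|_0$.

Let $\Pi$ be the $\mathfrak m$-orthogonal projection onto the rigid fields. By the Korn, Hardy and Poincaré inequalities, the three forms
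$$
\mathfrak a_0(u,\varphi)=(Du,D\varphi)_0,\qquad\mathfrak a+\mathfrak m,\qquad\mathfrak a_1(u,\varphi)=\mathfrak a(u,\varphi)+\mathfrak m(\Pi u,\varphi)
$$
are coercive on $V$. By (2.1), each is bounded by $C\|Du\|_s\|D\varphi\|_{-s}$ for $|s|\le s_0$. We give $V$ the inner product $\mathfrak a_1$.

### 3.1. Weighted estimates

For $\delta\le\delta_0/2$, let $u^\delta(w,y)=u(2\delta-w,y)$ where $w<\delta$, and let $u^\delta=u$ elsewhere.

**Lemma 3.1.** *Let $\mathfrak b$ be one of the three forms above, and put $\mathfrak b_z=z\mathfrak m+\mathfrak b$. Uniformly for $\operatorname{Re}z\ge0$, $|s|\le s_0$ and $u\in V$,*
$$
\|Du\|_s\lesssim\sup\{|\mathfrak b_z(u,\varphi)|:\ \varphi\in V,\ \|D\varphi\|_{-s}\le1\}.\tag{3.1}
$$

**Proof.** We use Widman's hole-filling argument [Wi]. Take first $\mathfrak b=\mathfrak a+\mathfrak m$, and put
$$
e(u)=w^b|Du|^2+\big(\kappa w^{b'}+(1+|z|)w^\alpha\big)|u|^2 .
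$$
Then $|\mathfrak b_z(u,u)|\simeq\int e(u)$. Suppose that $\mathfrak b_z(u,\cdot)=[H]$ with $H$ supported in $A_j$. For $k>j$, let $\delta=2^{-k-1}\delta_0$ and $\varphi=u-u^\delta$.

The field $\varphi$ is supported in $\{w\le\delta\}$, so $\mathfrak b_z(\varphi,\varphi)=-\mathfrak b_z(u^\delta,\varphi)$. The weights are nondecreasing in $w$, so $\int_{w<\delta}e(u^\delta)\lesssim\int_{A_k}e(u)$. It follows that
$$
\sum_{i>k}\int_{A_i}e(u)\le C\int_{A_k}e(u).
$$
These tails therefore decay geometrically. Thus $\|1_{A_k}Du\|_0\lesssim2^{-s_1(k-j)}\|H\|_0$ for $k\ge j$ and some $s_1>0$.

The adjoint of $H\mapsto Du$ is the same map for $\bar z$, which gives the corresponding decay for $k<j$. Hence this map is almost diagonal if $s_0<s_1$, and (3.1) follows by duality. The proof for $\mathfrak a_0$ is identical.

The form $\mathfrak a_1$ differs from $\mathfrak a+\mathfrak m$ by a term bounded by $C\|Du\|_0\|D\varphi\|_{-1/2}$. Together with coercivity, this gives (3.1) for $\mathfrak a_1$ when $s\ge0$. Duality gives the case $s<0$. ∎

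Define $\mathcal SH\in V$ by $[D\mathcal SH]=[H]$. Then $D\mathcal S$ is almost diagonal and $\mathcal SDu=u$. By composition with $\mathcal S$, every linear map of $V$ that is bounded in $\|D\cdot\|_{\pm s_0}$ is bounded in $\|D\cdot\|_{\mathbb H^0}$.

**Lemma 3.2** (Removal of the relabellings). *There are linear maps $\mathbb Q:V\to V$ and $g\mapsto\eta_g$ such that $\mathbb Q=0$ on $\mathcal N$, $(1-\mathbb Q)V\subset\mathcal N$, and, for $|s|\le s_0$,*
$$
\|D\mathbb Qu\|_s\lesssim\|Du\|_s,\qquad\int w^\beta|D\mathbb Qu|^2\lesssim\mathfrak w(u,u),\tag{3.2}
$$
$$
\langle\{g\},\mathbb Qu\rangle=\mathfrak w(\eta_g,u),\qquad\|D\eta_g\|_s\lesssim\|g\|_s .\tag{3.3}
$$

**Proof.** *Step 1: a right inverse of the divergence.* Let $\Lambda=(-\Delta_\Gamma)^{1/2}$, with $\Lambda^{-1}=0$ on $\ker\Lambda$. In $\mathcal C$ put
$$
Kh=\int_0^we^{-(w-w')\Lambda}h(w')\,dw',\qquad\mathcal VY=\mathsf j^{-1}\big(Y\partial_w-\nabla_\Gamma\Lambda^{-1}Y\big).
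$$
Then $\mathsf j\operatorname{div}\mathcal VY=(\partial_w+\Lambda)Y$ and $(\partial_w+\Lambda)K=1$.

For $p<1$, the operators $w^{-1}K$, $\Lambda K$ and $\partial_wK$ are bounded on $L^2(w^p)$. To see this, work on an eigenspace of $\Lambda$ with eigenvalue $\ell$. The first bound is Hardy's inequality. For the second, use $\ell e^{-\ell w/2}\le2/w$ when $w'<w/2$, and Young's inequality when $w'>w/2$. The third follows from the second.

Given $f$ with $\int\bar\rho f=0$, put $h=\bar\rho f$ and $Y=K(\mathsf jh)$. The remainder
$$
h_1=h-\operatorname{div}(\chi\mathcal VY)=(1-\chi)h-\chi'\mathsf j^{-1}Y
$$
has mean zero and is supported in $\bar A_0$. Let $\mathrm{Bog}$ be Bogovskiĭ's right inverse of the divergence on the connected domain $A_0$, with values in $H^1_0(A_0)$. Define
$$
\mathcal Gf=\bar\rho^{-1}\big(\chi\mathcal VY+\mathrm{Bog}\,h_1\big).
$$
Then $\operatorname{div}(\bar\rho\,\mathcal Gf)=\bar\rho f$, and $D\mathcal G$ is bounded on $L^2(w^p)$ for every $p<2\alpha+1$. This range contains $\beta$ and $b\pm2s_0$.

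*Step 2: the map $\mathbb Q$.* Put $\mathbb Qu=\mathcal G(\operatorname{div}(\bar\rho u)/\bar\rho)$. The algebraic properties are clear, and the case $p=\beta$ of Step 1 is the second bound in (3.2).

For the first bound, write $u=\mathsf j^{-1}(u^1\partial_w+u')$ with $u'$ tangent to $\Gamma$. Then
$$
Y=w^\alpha u^1+K\big(w^\alpha(\operatorname{div}_\Gamma u'-\Lambda u^1)\big),
$$
first for smooth $u$ and then by density. The bounds for $K$ with $p=b-2s-2\alpha$ give the claim.

*Step 3: the map $\eta_g$.* Let $h=\operatorname{div}(\bar\rho u)$. We have
$$
\langle\{g\},\mathbb Qu\rangle=\int(g_0-\alpha g_1\nabla w)\cdot\bar\rho\,\mathbb Qu+w\,g_1:\nabla(\bar\rho\,\mathbb Qu).
$$
Insert the definition of $\mathcal G$ and use $\partial_wY=\mathsf jh-\Lambda Y$. This gives
$$
\langle\{g\},\mathbb Qu\rangle=\int_\Omega wf_1h\,dx+\iint_{\mathcal C}(f_0Y+wf_2\Lambda Y)\,dw\,dy,
$$
where the $f_i$ are linear in $g$ and $\|f_i\|_s\lesssim\|g\|_s$.

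The adjoint $K^*f=\int_w^{\delta_0}e^{-(w'-w)\Lambda}f\,dw'$ satisfies $K^*(w\Lambda f)=w\Lambda K^*f+K^*\Lambda K^*f$. By duality, $K^*$, $\Lambda K^*$ and $\partial_wK^*$ are bounded on $L^2(w^p)$ for $p>-1$. Extend $K^*f$ by zero outside $\mathcal C$. We obtain $\langle\{g\},\mathbb Qu\rangle=\int\psi h$, where
$$
\psi=w\psi_1+\psi_2,\qquad\psi_1=f_1+\Lambda K^*f_2,\qquad\psi_2=K^*(f_0+\Lambda K^*f_2),
$$
and $\|\psi_1\|_s+\|D\psi_2\|_s\lesssim\|g\|_s$.

Since $\int h=0$, we may add a constant to $\psi_2$ so that $\int w^{\alpha-1}\psi=0$. By Hardy's inequality this constant is $O(\|g\|_s)$. Let $\eta'=\chi\psi_2\partial_w$ and $f=\alpha(\psi-\phi_{\eta'})/w$. Then $\|f\|_s\lesssim\|g\|_s$ and $\int\bar\rho f=0$. The field $\eta_g=\eta'+\mathcal Gf$ has $\phi_{\eta_g}=\psi$, which proves (3.3). ∎

### 3.2. The almost orthogonality

Define bounded nonnegative operators on $V$ by
$$
\mathfrak a_1(\mathcal Bu,\varphi)=\mathfrak w(u,\varphi),\qquad\mathfrak a_1(\mathcal Mu,\varphi)=\mathfrak m(u,\varphi).
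$$
We call $\mathcal B$ the relaxation operator. For $i\ge0$ let $\lambda_i=2^{-\varsigma i}\|\mathcal B\|$, and let $E_i$ be the spectral projection of $\mathcal B$ for $(\lambda_{i+1},\lambda_i]$. Let $E_\infty$ be the orthogonal projection onto $\ker\mathcal B=\mathcal N$.

**Lemma 3.3** (Almost orthogonality). *For $|s|\le s_0$,*
$$
\|DE_\infty u\|_s\lesssim\|Du\|_s,\qquad\|DE_iu\|_s\lesssim2^{si}\|E_iu\|_V .\tag{3.4}
$$
*Consequently,*
$$
\|Du\|_{\mathbb H^0}\simeq\|DE_\infty u\|_{\mathbb H^0}+\sum_i2^{s_0i/2}\|E_iu\|_{\ell^1L^2(V)},\tag{3.5}
$$
*and the analogous equivalence holds for time-independent $u$.*

**Proof.** Let $\mathcal S'=(1-\mathbb Q)\mathcal S$, so that $D\mathcal S'$ is a projection onto $D\mathcal N$. Define $\mathcal O$ by
$$
(\mathcal OH,H')_0=\mathfrak a_1(\mathcal S'H,\mathcal S'H')+(H-D\mathcal S'H,\,H'-D\mathcal S'H')_0 .
$$
This operator is positive definite and almost diagonal. By Schur's test, $w^{-s}\mathcal Ow^s\to\mathcal O$ in operator norm as $s\to0$. Hence $\mathcal O^{-1}$ is almost diagonal once $s_0$ is decreased; compare Jaffard [Ja]. The identity $(\mathcal ODE_\infty u,H')_0=\mathfrak a_1(u,\mathcal S'H')$ now gives the first bound in (3.4).

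Next let $u\in E_iV$ with $\|u\|_V=1$, and let $0\le s\le s_0$. Since $u=(1-E_\infty)\mathbb Qu$, Hölder's inequality and (3.2) give
$$
\|Du\|_{-s}\lesssim\|D\mathbb Qu\|_{-s}\lesssim\mathfrak w(u,u)^{s/\varsigma}\lesssim2^{-si}.
$$

For the opposite sign, take $\|D\varphi\|_{-s}\le1$ and $\delta=2^{-i-1}\delta_0$. Then $|\mathfrak a_1(u,\varphi^\delta)|\lesssim\|D\varphi^\delta\|_0\lesssim\delta^{-s}$. The field $\varphi'=\varphi-\varphi^\delta$ is supported in $\{w\le\delta\}$, so (2.1) gives $\mathfrak w(\varphi',\varphi')\lesssim\delta^{\varsigma-2s}$. Therefore
$$
|\mathfrak a_1(u,\varphi')|=|\mathfrak w(\mathcal B^{-1}u,\varphi')|\lesssim\lambda_i^{-1/2}\delta^{\varsigma/2-s}\lesssim\delta^{-s}.
$$
By (3.1), this completes the proof of (3.4).

Taking $s=\pm s_0$ gives $\|1_{A_k}DE_iu\|_0\lesssim2^{-s_0|k-i|}\|E_iu\|_V$. By duality, (3.4) also gives $\|E_iu\|_V\lesssim2^{-si}\|Du\|_s$. Applying this to each term of $u=\sum_k\mathcal S(1_{A_k}Du)$, we get
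$$
\|E_iu\|_V\lesssim\sum_k2^{-s_0|k-i|}\|1_{A_k}Du\|_0 .
$$
These two bounds imply (3.5). ∎

## 4. Proof of maximal $L^1$-regularity

**Lemma 4.1.** *Let $\mathcal T(z)$ be holomorphic in $\operatorname{Re}z>0$, with values in the operators between two Hilbert spaces, and suppose that $\|\mathcal T\|+\|\mathcal T'\|\le A$. Then the Laplace multiplier $\mathcal T(\partial_t)$ has norm $O(A)$ on $\ell^1L^2$.*

**Proof.** If $f$ is supported in $(N,N+1)$, then $\mathcal T(\partial_t)f$ vanishes for $t<N$. Plancherel's theorem gives $\|(1+t-N)\mathcal T(\partial_t)f\|_{L^2}\lesssim A\|f\|_{L^2}$. Apply the Cauchy–Schwarz inequality and sum over $N$. ∎

Convolution with a function in $L^1(\mathbb R_+)$ is also bounded on $\ell^1L^2$, by Minkowski's inequality.

### 4.1. Proof of Theorem 2.1

Put $\zeta=\xi+\eta_g$. By Lemma 3.2,
$$
\langle[D\Psi],\varphi\rangle=\mathfrak w(\zeta,\varphi)+\langle[h],(1-\mathbb Q)\varphi\rangle .\tag{4.1}
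$$
The system becomes
$$
\mathcal M\partial_tv+v+\mathcal B\zeta=\mathbf f+\mathcal M\Pi v,\qquad\partial_t\zeta=v+\mathbf g,\tag{4.2}
$$
where $\mathbf g=\eta_{\partial_tg}$ and $\mathfrak a_1(\mathbf f,\varphi)=\langle[f],\varphi\rangle-\langle[h],(1-\mathbb Q)\varphi\rangle$.

Call a $V$-valued function *controlled* if its norm $\|D\cdot\|_{\mathbb H^0}$ is bounded by the right-hand side in Theorem 2.1. By Lemmas 3.1 and 3.2, $\mathbf f$, $\mathbf g$, $e^{-t}v(0)$ and $e^{-t}\zeta(0)$ are controlled. By (4.1) and (3.1), it suffices to control $v$ and $\mathcal B\zeta$.

*Step 1: the system without $\mathcal M\Pi v$.* This system is uniquely solvable by the energy method. Subtract $e^{-t}(v(0),\zeta(0))$ to obtain zero initial data, and extend the right-hand sides by zero for $t>T$.

By (2.1) and (3.1), $\|D\mathcal Mu\|_{s_0}\lesssim\|Du\|_{-s_0}$. Hence $(1+z\mathcal M)^{-1}$ and its $z$-derivative are uniformly bounded in $\|D\cdot\|_{\pm s_0}$. Lemma 4.1, applied between each pair of layers, shows that $v^1=(1+\mathcal M\partial_t)^{-1}\mathbf f$ is controlled.

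Let $\mathcal P(z)=z\mathcal M+1+z^{-1}\mathcal B$. Its real part is at least $1$, so $\|\mathcal P^{-1}\|\le1$. With $\mathcal T=\mathcal P^{-1}\mathcal B$, the Laplace transform gives
$$
\partial_t(v-v^1)=-\mathcal T(\partial_t)(v^1+\mathbf g).
$$
The operator $z^{-1}\mathcal T=1-\mathcal P^{-1}(1+z\mathcal M)$ is uniformly bounded, as one sees from the right side for $|z|\le1$ and from the left side for $|z|\ge1$. Hence so is
$$
\mathcal T'=-\mathcal P^{-1}\mathcal M\mathcal T+(z^{-1}\mathcal T)^2 .
$$
Lemma 4.1 bounds $\partial_t(v-v^1)$ in $\ell^1L^2(V)$. Since $\mathcal M$ improves the weight, the function
$$
\mathcal M\partial_tv=\mathbf f-v^1+\mathcal M\partial_t(v-v^1)
$$
is controlled.

Now $\partial_t\zeta+\mathcal B\zeta=\mathbf f+\mathbf g-\mathcal M\partial_tv$. The bound $\|\mathcal Be^{-t\mathcal B}E_i\|\le\lambda_ie^{-\lambda_{i+1}t}$ has time integral $2^\varsigma$, independently of $i$. By (3.5), $\mathcal B\zeta$ is controlled. So is $v=\mathbf f-\mathcal M\partial_tv-\mathcal B\zeta$.

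*Step 2: the rigid part.* For rigid $r$, let $v_r$ solve the system of Step 1 with $v_r(0)=r$ and all other data zero. Put $\mathsf k(t)r=\Pi v_r(t)$. By Step 1, $v_r\in L^1(\mathbb R_+;V)$, so $\mathsf k$ is an integrable matrix function. Duhamel's formula for (4.2) reads
$$
\Pi v=\Pi v^0+\mathsf k*\Pi v,
$$
where $v^0$ is the controlled solution from Step 1.

We use the Paley–Wiener theorem [GLS, Chapter 2, Theorem 4.1]: if $\mathsf k\in L^1(\mathbb R_+)$ and $1-\hat{\mathsf k}(z)$ is invertible for $\operatorname{Re}z\ge0$, then the resolvent kernel of $\mathsf k$ belongs to $L^1(\mathbb R_+)$. To check invertibility, note that $\hat v_r$ is continuous on $\operatorname{Re}z\ge0$ and satisfies, for $z\neq0$,
$$
z\,\mathfrak m(\hat v_r,\varphi)+\mathfrak a(\hat v_r,\varphi)+z^{-1}\mathfrak w(\hat v_r,\varphi)=\mathfrak m(r-\Pi\hat v_r,\varphi).\tag{4.3}
$$
Suppose that $\Pi\hat v_r(z)=r\ne0$.

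If $z\ne0$, test with $\hat v_r$ and take real parts. This forces $\kappa=0$, $z=i\omega$ and $\hat v_r=r$. Then $\mathcal Wr=\omega^2\bar\rho r$, that is, $\nabla(r\cdot\nabla\Phi)=\omega^2r$. The real or imaginary part of $r$ contradicts (R).

If $z=0$, multiply (4.3) by $z$ and let $z\to0$ to get $\hat v_r(0)\in\mathcal N$. Then test (4.3) with $\hat v_r(0)$ and let $z\to0$. This gives $\mathfrak a(\hat v_r(0),\hat v_r(0))=0$. Hence $\kappa=0$ and $r\in\mathcal N$, so $r\cdot\nabla\Phi=0$, again contradicting (R).

Thus $\Pi v$ is controlled. Step 1, with $\mathbf f+\mathcal M\Pi v$ in place of $\mathbf f$, finishes the proof. ∎

### 4.2. Estimate for the normal derivative

**Proof of Proposition 2.3.** Subtracting $e^{-t}v_0$, we may assume $v_0=0$. By Lemma 2.2(c), only $\partial_wv$ on the layers $k\ge1$ needs to be estimated.

Use the mass variable $\varrho=w^\beta/\beta$, for which $v=\partial_\varrho(w^bU)$. The function $Y=\chi w^bU$ has zero boundary values in $\varrho$ and solves
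$$
\partial_tY+\mathcal DY=w^bH',\qquad\mathcal D=-\mathbb N\,w^{b+\alpha}\partial_\varrho^2 .
$$
Here $H'-\chi H$ is supported in $A_0$ and is linear in $U$ and $v$. By Hardy's inequality, the Dirichlet operator $\mathcal D$ is positive definite and self-adjoint on $L^2(w^{-b}dw\,dy)$.

Consider $(z+\mathcal D)Y=w^bH'$, with $\operatorname{Re}z\ge0$ and $H'$ supported in $A_j$. Write $|f|_k=2^{k/2}\|f\|_{L^2(A_k)}$. The resolvent bound gives
$$
(1+|z|)\,|w^{-b}Y|_k\lesssim2^{-(b+1)(j-k)/2}|H'|_j\qquad(k\le j+1).
$$
Between $A_j$ and $\Gamma$ we have $\operatorname{Re}(\partial_\varrho^2Y,Y)_{L^2(\Gamma)}\ge0$. Thus $\|Y\|_{L^2(\Gamma)}$ is convex in $\varrho$ there and vanishes at $\varrho=0$. So $\|Y\|_{L^2(\Gamma)}/\varrho$ is nondecreasing, and
$$
(1+|z|)\,|w^{-b}Y|_k\lesssim2^{-\varsigma(k-j)}|H'|_j\qquad(k>j+1).
$$
The multiplier $z(z+\mathcal D)^{-1}$ and its derivative satisfy the same off-diagonal bounds, up to a factor $1+|k-j|$. Since $0\le a<(b+1)/2$, Lemma 4.1 and the equation give
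$$
\|w^{-b}\partial_tY\|_{\mathbb M^0_a}+\|w^\alpha\partial_\varrho^2Y\|_{\mathbb M^0_a}\lesssim\|H'\|_{\mathbb M^0_a}.
$$
On the layers $k\geq1$ we have $w^\alpha\partial_\varrho^2Y=\partial_wv$.

The conormal derivatives of $Y$ lie in the same energy class, because $Dv\in\mathbb H^m$. The commutators of $\mathcal D$ with $R$ and $w\partial_w$ have the form $c(y)w^{b+\alpha}\partial_\varrho^2$. Induction on the number of derivatives completes the proof. ∎

**Proof of Proposition 2.4.** Lions' theorem gives a unique solution $v\in L^2V$, with $\bar\rho\,\partial_tv\in L^2V^*$. The flow of a field $Z$ at time $h$ preserves $\bar\Omega$ and multiplies $w$ by a smooth factor $1+O(h)$. Difference quotients along these flows therefore give $Z^Iv\in L^2V$ for $|I|\le m$.

By (2.4) and Lemma 2.2(e), $e^{-t}Z^I(v-v_0)$ solves the problem for the form $\mathfrak a+\mathfrak m$. Its source involves only the data and conormal derivatives of $Dv$ of lower order. Lemma 3.1, Plancherel's theorem and induction give the $\mathbb H^m$ bound.

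Next apply $w^{-b}\mathcal I$ to the equation. By (2.3), Lemma 2.2 and Proposition 2.3, for $0\le a\le a_0$,
$$
\|Dv\|_{\mathbb M^l_a}\lesssim\|Dv\|_{\mathbb M^l_{a+1/4}}+\|\Theta\|_{\mathbb E}+\|Dv_0\|_{\mathbb E_\infty}.
$$
For $a\ge a_0$ the left side is bounded by the $\mathbb H^m$ norm. Finitely many steps therefore reach $a=0$.

The proof for $\Psi$ is the same, except that (2.3) gives $\partial_w\Psi$ directly. ∎

## 5. Div-curl structure and multi-linear estimates

Let $\mathbb E'=\mathbb M^{l+1}_{1/2}\cap\mathbb M_0^{l-1}$. By Lemma 2.2(b), $\|f\|_{\mathbb E'}+\|Zf\|_{\mathbb E'}\lesssim\|f\|_{\mathbb E}$.

**Lemma 5.1.** *For $\mathbb X\in\{\mathbb E,\mathbb E',\mathbb M_0^l\}$, the space $\mathbb X_\infty$ is an algebra and $\|fg\|_{\mathbb X}\lesssim\|f\|_{\mathbb X_\infty}\|g\|_{\mathbb X}$. For smooth $\mathsf N$, the map $f\mapsto\mathsf N(x,f)$ is Lipschitz on a small ball of $\mathbb E_\infty$.*

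**Proof.** In each term of the Leibniz rule or the chain rule, all factors but one carry at most $l-n-1$ derivatives. By Lemma 2.2(a), these factors are bounded in $L^\infty(A_k)$, in their own time norm, uniformly in $k$. Apply Hölder's inequality on each layer. The Lipschitz property then follows from the mean value theorem. ∎

Let $v$ solve (1.3) on $(0,T)$, $T<\infty$, and suppose that
$$
\varepsilon:=\varepsilon_0+\|Dv\|_{\mathbb E}
$$
is small. Then $\|D\xi\|_{\mathbb E_\infty}\le\varepsilon$. Define $\Psi$ by $F=[D\Psi]$, and put
$$
\mathcal E=\|(Dv,D\Psi)\|_{\mathbb E},\qquad\mathcal E_j=\|(Dv,D\Psi)\|_{\mathbb H^j},\qquad\mathcal E_{-1}=0 .
$$
Proposition 2.4 gives $D\Psi\in\mathbb E_\infty$, so $\mathcal E$ is finite. By Lemma 5.1,
$$
\|\Sigma-\mathbb S(\nabla v)\|_{\mathbb E}+\|(J^{1-\theta'}-1)v\|_{\mathbb E}+\|\partial_t(g(\xi)-g^{\rm lin}(\xi))\|_{\mathbb E}\lesssim\varepsilon\mathcal E .\tag{5.1}
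$$

**Proposition 5.2** (Div-curl estimate). *For $|I|\le m$ let $F^I=\tilde Z^IF$. There is $h^I$ such that $F^I=[h^I]$ on $\mathcal N$ and*
$$
\|h^I\|_{\mathbb H^0}\lesssim\mathcal E_{|I|-1}+\varepsilon\mathcal E .
$$

**Proof.** With $G=F/\bar\rho$, the first form in (1.4) says that $d\sigma=\sum_iG_i\,dX_i$. Lie derivatives commute with $d$, so
$$
\nabla Z^I\sigma=\sum(\nabla Z^{I_2}X)^\top Z^{I_1}G,
$$
where the sum runs over the splittings of $I$ into two complementary subwords. The left side is curl-free, and $\bar\rho\varphi$ is divergence-free for $\varphi\in\mathcal N$. Hence
$$
\sum\langle F^{I_1},\varphi\cdot\nabla Z^{I_2}X\rangle=0\qquad(\varphi\in\mathcal N).\tag{5.2}
$$

For $\varphi\in\mathcal N$ we have $\varphi\cdot\nabla w=-\alpha^{-1}w\operatorname{div}\varphi$. Consequently there are smooth $c_Z$ such that
$$
\varphi\cdot\nabla=\sum_Z(c_Z\cdot D\varphi)\,Z,\qquad\operatorname{div}(w^b\varphi)=(1-\theta)w^b\operatorname{div}\varphi .\tag{5.3}
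$$
Every term of (5.2) is therefore meaningful. If $|I_2|\le m/2$, then $\varphi\cdot\nabla Z^{I_2}X\in V$. Otherwise $Z^{I_1}G$ is bounded, and the pairing is an absolutely convergent integral by Hardy's inequality.

To justify (5.2) at our regularity, translate $\xi$ inward along $\partial_w$ and mollify. The approximations converge in the conormal $L^2(w^b)$ norms and stay bounded in the conormal $L^\infty$ norms of order at most $l-n$. Each term passes to the limit.

By (2.4), $F^{I_1}=[\Theta]$, where $\Theta$ is a combination of conormal derivatives of $D\Psi$ of order at most $|I_1|$. Insert $X=x+\xi$ in (5.2). The terms containing $x$ give $\langle F^I,\varphi\rangle$, together with terms of size $\mathcal E_{|I|-1}$. For $\eta=Z^{I_2}\xi$ we have
$$
\langle[\Theta],\varphi\cdot\nabla\eta\rangle=\int w^b\Big(\Theta_0\cdot(\nabla\eta\,\varphi)+\Theta_1:(\nabla\eta\nabla\varphi)+\Theta_1:(\varphi\cdot\nabla)\nabla\eta\Big).\tag{5.4}
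$$

If $|I_2|\le m/2$, then $\nabla\eta$ and $Z\nabla\eta$ are $O(\varepsilon)$ in $L^\infty$. By (5.3), the right side of (5.4) equals $\langle[h],\varphi\rangle$ with $|h|\lesssim\varepsilon|\Theta|$.

If $|I_2|>m/2$, integrate the last term by parts, first for smooth $\eta$. By (5.3) there is no boundary term, and the result is
$$
-\int w^b\big((\varphi\cdot\nabla)\Theta_1+(1-\theta)(\operatorname{div}\varphi)\Theta_1\big):\nabla\eta .
$$
We again obtain $\langle[h],\varphi\rangle$, now with $|h|\lesssim(|\Theta|+\sum_Z|Z\Theta|)\,|\nabla\eta|$. The first factor is $O(\mathcal E)$ in $\ell^1L^2(L^\infty(A_k))$, uniformly in $k$. The second is $O(\varepsilon)$ in $\mathbb H^0_\infty$.

In both cases $\|h\|_{\mathbb H^0}\lesssim\varepsilon\mathcal E$. ∎

## 6. The proof of the main theorem

We keep the notation of Section 5.

### 6.1. The conormal estimate

Let $|I|=j\le m$, and define $\Psi^I$ by $F^I=[D\Psi^I]$. Apply $\tilde Z^I$ to (1.3) and to $F=\{g(\xi)\}$. By (2.2), (2.4), (5.1) and Lemma 2.2(e),
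$$
\bar\rho\,\partial_tZ^Iv+\mathcal LZ^Iv+F^I=[f^I],\qquad F^I=\mathcal WZ^I\xi+\{g^I\},
$$
where
$$
\|(f^I,\partial_tg^I)\|_{\mathbb H^0}\lesssim\mathcal E_{j-1}+\varepsilon\mathcal E,\qquad\|g^I(0)\|_{\mathbb H^0_\infty}\lesssim\varepsilon_0 .
$$
Proposition 5.2 supplies the remaining hypothesis of Theorem 2.1. Also $\|D(Z^I\Psi-\Psi^I)\|_{\mathbb H^0}\lesssim\mathcal E_{j-1}$, because $D\mathcal S$ is almost diagonal. Hence $\mathcal E_j\lesssim\varepsilon_0+\mathcal E_{j-1}+\varepsilon\mathcal E$. By induction,
$$
\mathcal E_m\lesssim\varepsilon_0+\varepsilon\mathcal E .\tag{6.1}
$$

### 6.2. The uniform estimate on the layers

Fix $0\le a\le a_0$ and put
$$
\mathcal R_a=\varepsilon_0+\varepsilon\mathcal E+\|(Dv,D\Psi)\|_{\mathbb M^{l+2}_{a+1/2}} .
$$
For functions on $\mathcal C$, write $f\approx f'$ if $\|f-f'\|_{\mathbb M_a^l}\lesssim\mathcal R_a$. By Lemma 2.2, the following are $\approx0$:

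- $v$, $Rv$, $w\mathsf ZDv$, and the same expressions in $\Psi$;
- $f$ and $w\mathsf Zf$, whenever $\|f\|_{\mathbb E}\lesssim\varepsilon\mathcal E$;
- $w\mathcal A_{b+1}f$, whenever $\|f\|_{\mathbb M^l_{a+1/2}}\lesssim\mathcal R_a$, because $a+\frac12<b+1$;
- $\mathcal A_\beta f$ and $\mathcal A_{b'+1}f$, whenever $f\approx0$.

In particular, smooth coefficients of $Dv$ and $D\Psi$ may be frozen at $w=0$.

Let $\pi=w^{-b}\mathcal IF$. Applying (2.3) to $F=[D\Psi]$ and to (1.3), we get
$$
\pi\approx-|\nabla w|^2\partial_w\Psi,\qquad\partial_tU-\mathbb N\partial_wv+\pi\approx0 .\tag{6.2}
$$
For the friction term we used $b'+1\ge b$. Formula (2.3) also gives
$$
\|\pi\|_{\mathbb M^{l+1}_{a+1/2}}\lesssim\mathcal R_a,\qquad\|\pi\|_{\mathbb E'}+\|\pi\|_{\mathbb M^l_0}\lesssim\mathcal E .
$$
We claim that $\pi\approx0$.

*Tangential components.* By (1.4), $F\cdot RX=\bar\rho R\sigma$. Apply $w^{-b}\mathcal I$ and integrate both sides by parts in $w$:
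$$
\pi\cdot RX=\beta^{-1}w^\varsigma R\sigma+w\,\mathcal A_{b+1}\big(\pi\cdot\partial_wRX-\beta^{-1}w^\varsigma\partial_wR\sigma\big).\tag{6.3}
$$
We have $w^\varsigma\nabla\sigma=(\nabla X)^\top w^{1-b}F$ and $w^{1-b}F=\mathsf ZD\Psi$. Lemma 5.1 for $\mathbb E'$ therefore gives
$$
\|w^\varsigma\nabla\sigma\|_{\mathbb M^{l+1}_{a+1/2}}+\|\pi\cdot\partial_wRX\|_{\mathbb M^l_{a+1/2}}\lesssim\mathcal R_a .
$$
Lemma 2.2(c), with index $a+\varsigma$, gives $w^\varsigma R\sigma\approx0$. So the right side of (6.3) is $\approx0$. Since also $\pi\cdot R\xi\approx0$ and $w\pi\approx0$, the components of $\pi$ orthogonal to $\nu$ are $\approx0$.

*Normal component.* Here the pressure is damped through the viscous stress, as in Hoff's use of the effective flux [Ho]. A subscript $\nu$ denotes the component along $\nu(y)$. Differentiate the second formula in (2.3) in time, and use (2.2) and $\gamma/\beta=1/\alpha$. Together with (6.2), this gives
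$$
w^{-\varsigma}\partial_t\pi_\nu\approx-\alpha^{-1}|\nabla w|^2\partial_wv_\nu,\qquad\partial_tU_\nu+\pi_\nu\approx(2\mu+\mu')|\nabla w|^2\partial_wv_\nu .
$$
Put $\varpi=w^\varsigma/(\alpha(2\mu+\mu'))$ and $p=\pi_\nu+\varpi U_\nu$. Since $U\approx0$,
$$
\partial_tp+\varpi p=\varpi H,\qquad H\approx0,\qquad p(0)=\varpi p_0,
$$
where $p_0$ is $O(\varepsilon_0)$ in $(\mathbb M^l_0)_\infty$ by (2.3).

On $A_k$, the kernel $\varpi e^{-\varpi t}$ is at most $C2^{-\varsigma k}\exp(-c2^{-\varsigma k}t)$. The $L^1$ and $\ell^1L^2$ norms of this function are bounded uniformly in $k$. Hence $\|p\|_{\mathbb M^0_a}\lesssim\mathcal R_a$. Conormal derivatives are estimated by induction, using $R\varpi=0$ and $w\partial_w\varpi=\varsigma\varpi$. Thus $p\approx0$, and the claim follows.

By (6.2), Proposition 2.3, Lemma 2.2(b) and (6.1),
$$
\|(Dv,D\Psi)\|_{\mathbb M^l_a}\lesssim\mathcal R_a\lesssim\varepsilon_0+\varepsilon\mathcal E+\|(Dv,D\Psi)\|_{\mathbb M^l_{a+1/4}} .
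$$
For $a\ge a_0$ the left side is bounded by $\mathcal E_m$. Finitely many steps reach $a=0$ and give $\mathcal E\lesssim\varepsilon_0+\varepsilon\mathcal E$. So there are $\varepsilon_1$ and $C_0$, independent of $T$, such that
$$
\varepsilon\le\varepsilon_1\quad\Longrightarrow\quad\varepsilon+\mathcal E\le C_0\varepsilon_0 .\tag{6.4}
$$

### 6.3. Existence and uniqueness

Using Lemma 2.2(e), write (1.3) as $\bar\rho\,\partial_tv+\mathcal Lv=[\Theta(v)]$. Consider a time interval of length $\tau\le2$ on which $D\xi$ and $D\tilde\xi$ are $O(\varepsilon)$ in $\mathbb E_\infty$, and suppose that $\xi=\tilde\xi$ at its left end. On this interval Lemma 5.1 gives
$$
\begin{aligned}
\|\Theta(v)\|_{\mathbb E}&\lesssim\varepsilon\big(\|Dv\|_{\mathbb E}+\tau^{1/2}\big),\\
\|\Theta(v)-\Theta(\tilde v)\|_{\mathbb E}&\lesssim\big(\varepsilon+\tau^{1/2}(1+\|Dv\|_{\mathbb E})\big)\|D(v-\tilde v)\|_{\mathbb E}.
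\end{aligned}\tag{6.5}
$$

Suppose that a solution with small $\varepsilon$ is given on $(0,T)$, where $T\ge0$. Let $v^\flat$ solve the linear problem on $(0,T+1)$ with datum $v_0$ and source $1_{t<T}[\Theta(v)]$. It coincides with $v$ for $t<T$.

By Proposition 2.4, $\|Dv^\flat\|_{\mathbb E(T,T+1)}\lesssim\varepsilon$. If $T>1$, we apply that proposition after multiplying $v^\flat$ by a time cut-off which vanishes for $t\le T-1$ and equals $1$ for $t\ge T$. The constant is thus independent of $T$.

On $(T,T+\tau)$ we seek $v=v^\flat+v^\sharp$, where $v^\sharp$ solves the linear problem with zero datum and source $[\Theta(v)]$. By (6.5) and Proposition 2.4, this defines a contraction on the ball $\|Dv^\sharp\|_{\mathbb E}\le\varepsilon$ when $\tau$ and $\varepsilon$ are small.

The solution therefore extends by a fixed time $\tau$, and $\varepsilon$ grows at most by a fixed factor $C_1$. Decrease $\varepsilon_1$ so that this step applies, and choose $\varepsilon_*$ with $C_1C_0\varepsilon_*\le\varepsilon_1$. Then (6.4) restores the bound $C_0\varepsilon_0$ after every step. We obtain a global solution satisfying (6.4) with $T=\infty$.

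Uniqueness follows from the second estimate in (6.5), applied on a short interval after the last time at which two solutions agree.

### 6.4. Convergence to rest

By Lemma 2.2(a), for $|I|\le l-n$,
$$
\sup_k\int_0^\infty\|Z^IDv\|_{L^\infty(A_k)}dt\lesssim\varepsilon_0 .
$$
Hence $X(t)$ is uniformly bi-Lipschitz. Integrate along $\partial_w$ and sum the widths $2^{-k}$ of the layers. This shows that $Z^Iv$ and $w\nabla v$ belong to $L^1(\mathbb R_+;L^\infty(\Omega))$. So $X(t)\to X_\infty$ as stated, and $\sigma(t)$ converges uniformly to some $\sigma_\infty$.

The force $F(t)$ converges locally uniformly and belongs to $L^1(\mathbb R_+;V^*)$. Its limit is therefore zero, and $\sigma_\infty$ is a constant $c$.

The limit density on $X_\infty(\Omega)$ is thus $(c-\Phi)^\alpha$, and $\Phi=c$ on the boundary of that set. Hence $X_\infty(\Omega)$ is a component of $\{\Phi<c\}$. Being close to $\Omega$, it contains a fixed minimum point of $\Phi$ in $\Omega$. The mass of this component is strictly increasing in $c$. Conservation of mass gives $c=0$ and $X_\infty(\Omega)=\Omega$.

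Finally, $v\in L^2(\mathbb R_+;V)$ and $\bar\rho\,\partial_tv\in L^2(\mathbb R_+;V^*)$. So $\mathfrak m(v,v)$ and its derivative are integrable, and $\mathfrak m(v,v)\to0$. This proves Theorem 1.1. ∎

## 7. Appendix

**Proof of Corollary 1.2.** We construct the initial labelling by Moser's method [Mo]. By the implicit function theorem there is a diffeomorphism $\Upsilon:\bar\Omega\to\bar\Omega_0$, close to the identity in $C^{m+2}$, such that $(\sigma_0-\Phi)\circ\Upsilon=w$ near $\Gamma$. Then
$$
(\rho_0\circ\Upsilon)\det\nabla\Upsilon=\bar\rho(1+f),
$$
where $f$ is small in $C^{m+1}(\bar\Omega)$ and $\int\bar\rho f=0$.

The field $-\chi\,\mathsf j^{-1}w\,\mathcal A_\beta(\mathsf jf)\,\partial_w$ solves $\operatorname{div}(\bar\rho\eta)=-\bar\rho f$ near $\Gamma$. The error has mean zero and compact support in $\Omega$, and Bogovskiĭ's operator removes it. We obtain a solution $\eta$ in $\Omega$ which is small in $C^{m+1}$ and vanishes on $\Gamma$.

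Let $\Xi$ be the time-one map of the field $\eta/(1+tf)$. It carries the density $\bar\rho$ to $\bar\rho(1+f)$. Hence $X_0=\Upsilon\circ\Xi$ satisfies $(\rho_0\circ X_0)\det\nabla X_0=\bar\rho$, and both $X_0-x$ and $u_0\circ X_0$ are small in $C^{m+1}(\bar\Omega)$.

Apply Theorem 1.1 to these data, and set
$$
\Omega_t=X(t,\Omega),\qquad\rho=(\bar\rho/J)\circ X^{-1},\qquad u=v\circ X^{-1}.
$$
Since $\rho^{\gamma-1}\circ X=wJ^{-1/\alpha}$ and $X$ is uniformly bi-Lipschitz, $\rho^{\gamma-1}$ is comparable to the distance to $\partial\Omega_t$. The remaining assertions follow from Section 6.4. ∎

## References

[BD] D. Bresch, B. Desjardins, Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model, *Comm. Math. Phys.* 238 (2003).

[Ca] H. Cao, Nonlinear stability of linearly expanding Goldreich–Weber solutions for the Navier–Stokes–Poisson system with degenerate viscosity under radial perturbations, arXiv:2607.28960.

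[CZZ] G.-Q. G. Chen, J. Zhang, S. Zhu, Global well-posedness of the vacuum free boundary problem for the degenerate compressible Navier–Stokes equations with large data of spherical symmetry, arXiv:2601.06620.

[CS] D. Coutand, S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, *Arch. Ration. Mech. Anal.* 206 (2012).

[DG] G. Da Prato, P. Grisvard, Sommes d'opérateurs linéaires et équations différentielles opérationnelles, *J. Math. Pures Appl.* 54 (1975).

[DHMT] R. Danchin, M. Hieber, P. B. Mucha, P. Tolksdorf, Free boundary problems via Da Prato–Grisvard theory, arXiv:2011.07918.

[DT] R. Danchin, P. Tolksdorf, Critical regularity issues for the compressible Navier–Stokes system in bounded domains, arXiv:2201.03823.

[GP] J.-F. Gerbeau, B. Perthame, Derivation of viscous Saint-Venant system for laminar shallow water; numerical validation, *Discrete Contin. Dyn. Syst. B* 1 (2001).

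[GLS] G. Gripenberg, S.-O. Londen, O. Staffans, *Volterra Integral and Functional Equations*, Cambridge University Press, 1990.

[GWW] G. Gui, C. Wang, Y. Wang, Local well-posedness of the vacuum free boundary of 3-D compressible Navier–Stokes equations, arXiv:1905.09456.

[Ho] D. Hoff, Global solutions of the Navier–Stokes equations for multidimensional compressible flow with discontinuous initial data, *J. Differential Equations* 120 (1995).

[HXY] S. Hu, Z. Xin, Y. Yuan, Expanding solutions to the compressible Navier–Stokes equations with degenerate viscosities in spherical symmetry: global existence and inviscid limit, arXiv:2608.25394.

[Ja] S. Jaffard, Propriétés des matrices « bien localisées » près de leur diagonale et quelques applications, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 7 (1990).

[JM] J. Jang, N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, *Comm. Pure Appl. Math.* 68 (2015).

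[LM] D. Lannes, G. Métivier, The shoreline problem for the one-dimensional shallow water and Green–Naghdi equations, *J. Éc. polytech. Math.* 5 (2018).

[LWX] H.-L. Li, Y. Wang, Z. Xin, On the vacuum free boundary problem of the viscous Saint-Venant system for shallow water in two dimensions, *Math. Ann.* (2025).

[LXY] T.-P. Liu, Z. Xin, T. Yang, Vacuum states for compressible flow, *Discrete Contin. Dyn. Syst.* 4 (1998).

[LG] F. López-García, Weighted Korn inequalities on John domains, *Studia Math.* 241 (2018).

[LXZ] T. Luo, Z. Xin, H. Zeng, Nonlinear asymptotic stability of the Lane–Emden solutions for the viscous gaseous star problem with degenerate density dependent viscosities, *Comm. Math. Phys.* 347 (2016).

[Ma] F. Marche, Derivation of a new two-dimensional viscous shallow water model with varying topography, bottom friction and capillary effects, *Eur. J. Mech. B Fluids* 26 (2007).

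[Mo] J. Moser, On the volume elements on a manifold, *Trans. Amer. Math. Soc.* 120 (1965).

[OS] T. Ogawa, S. Shimizu, Maximal $L^1$-regularity and free boundary problems for the incompressible Navier–Stokes equations in critical spaces, arXiv:2211.06952.

[OZ] Y. Ou, H. Zeng, Global strong solutions to the vacuum free boundary problem for compressible Navier–Stokes equations with degenerate viscosity and gravity force, *J. Differential Equations* 259 (2015).

[Su] L. Sundbye, Global existence for the Dirichlet problem for the viscous shallow water equations, *J. Math. Anal. Appl.* 202 (1996).

[Th] W. C. Thacker, Some exact solutions to the nonlinear shallow-water wave equations, *J. Fluid Mech.* 107 (1981).

[VY] A. Vasseur, C. Yu, Existence of global weak solutions for 3D degenerate compressible Navier–Stokes equations, *Invent. Math.* 206 (2016).

[Wi] K.-O. Widman, Hölder continuity of solutions of elliptic systems, *Manuscripta Math.* 5 (1971).
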